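\documentclass{article}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\diag}{\mathrm{diag}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{Deterministic methods for Ising partition functions\\ up to the spectral threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An Ising model satisfies the \textit{spectral condition} when the eigenvalues of its interaction matrix lie in an interval of length $1-\delta<1$. Markov chains approximate the partition function throughout this range, and the problem is NP-hard for every length above $1$. Known deterministic algorithms need other hypotheses, such as bounded $\ell_1$ norms of the rows, ferromagnetic couplings or random couplings. We give a deterministic algorithm for the whole range, with worst-case couplings and arbitrary external fields. For fixed $\delta$ and $n$ spins, it attains relative error $\varepsilon$ in time $\exp\{O(\log^3(n/\varepsilon))\}$. It attains any fixed accuracy for the free energy per spin in polynomial time.

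The method resembles the treatment of intractable normalizers in selective inference by Panigrahi and Taylor. A Gaussian randomization makes the integrand \textit{separable}, and a convex optimization gives a first approximation. We compute the remaining correction with a Langevin walk, and use the explicit \textit{inversion map} of the walk to prove that limited independence can replace its Gaussian noise. The same algorithm approximates well-conditioned Gaussian box probabilities to relative error, however small they are.
\end{abstract}

%--------------------------------------------------
\section{Introduction}
%--------------------------------------------------

The papers \cite{BB,EKZ,AJKPV} identified a condition on eigenvalues under which every Ising model is easy to sample, and hence has a randomized polynomial-time approximation scheme for its partition function. The condition allows dense interactions of both signs, including spin glasses at constant temperature. It is also sharp: \cite{GKK}, confirming a conjecture of \cite{Kunisky}, proved that approximation is NP-hard beyond it. Whether the same range can be reached without randomness is a basic case of the problem of derandomizing Markov chain Monte Carlo \citep{FGWWY}. To our knowledge it has remained open even for subexponential running time.

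Deterministic methods have so far used other hypotheses. Correlation decay and polynomial interpolation \citep{Weitz,BarvinokBook,BB21} work under tree uniqueness or bounds on the $\ell_1$ norms of the rows of the interaction matrix. The Lee--Yang approach of \cite{LSS} needs ferromagnetic couplings. The derandomizations in \cite{FGWWY,CFGZZ} use local couplings on sparse graphs. Convex relaxations \citep{JKR} lose a factor $e^{O(n)}$ under the spectral condition. Closest to our result is the quasi-polynomial algorithm of \cite{BHLLR} for mean-field spin glasses. For those models it reaches lower temperatures than ours, but its guarantee holds with high probability over random couplings and does not cover a worst-case matrix.

\subsection{The normalizer under the spectral condition}

For a symmetric $J\in\R^{n\times n}$ and $h\in\R^n$, write
\[
Z(J,h)=\sum_{\sigma\in\{-1,1\}^n}\exp\Big(\tfrac12\sigma^TJ\sigma+h^T\sigma\Big),
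\qquad w(J)=\lambda_{\max}(J)-\lambda_{\min}(J).
\]
Throughout, $C$ denotes an absolute constant.

\begin{theorem}\label{thm:ising}
There is a deterministic algorithm that takes rational $J,h$, $\delta\in(0,1]$ and $\varepsilon\in(0,n]$ with $w(J)\le1-\delta$, and returns $\widehat F$ with $|\widehat F-\log Z(J,h)|\le\varepsilon$. Its running time is a polynomial in the input length times
\[
\exp\big\{C\delta^{-3}\ell^2(\ell+\log n)\big\},\qquad \ell=\log\frac{2n}{\varepsilon\delta}.
\]
\end{theorem}

For fixed $\delta$, the theorem gives
\begin{itemize}
\item relative error $1/\mathrm{poly}(n)$ in time $n^{O(\log^2n)}$;
\item the free energy $n^{-1}\log Z$ to any fixed accuracy in polynomial time;
\item the best possible threshold, since by \cite{GKK} the first guarantee for any fixed width above $1$ would put NP in quasi-polynomial time.
\end{itemize}
We do not obtain polynomial time for relative error.

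A related normalizer is studied by \cite{PT}, who approximate the probability of a selection event. They use the inversion map of \cite{Tian}, which writes the randomization in a convex program explicitly in terms of the solution. Independent randomization then separates the constraints, which can be integrated one at a time, and a convex optimization approximates what remains. Their guarantee is on the large deviation scale. We use an inversion map as a \textit{certificate}: it lets finitely many moments verify a polynomial approximation to the output of a long randomized computation.

\subsection{A motivating example}

Let $H$ be a symmetric Hadamard matrix and $J=0.49H/\sqrt n$. Then $w(J)=0.98$, so Theorem~\ref{thm:ising} applies for every $h$. The interaction graph is complete and every row has $\ell_1$ norm $0.49\sqrt n$. The mean-field error bound $O((n\|J\|_F)^{2/3})$ of \cite{JKR} is of order $n$.

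Nor does the spectral condition give the zero-free region that interpolation in the temperature would need. Join a central spin to $m$ leaves with couplings $a=1/(4\sqrt m)$, so that $w(J)=1/2$. Give the leaves field $1$ and the center field $h_0$. For complex $|\beta|\le1$, the value $Z(\beta J,h)$ vanishes when
\[
u(\beta):=2h_0+m\log\frac{\cosh(1+\beta a)}{\cosh(1-\beta a)}=i\pi .
\]
Choose $h_0$ so that $u(1/2)=0$. Then $u(\beta)=\frac12\sqrt m\tanh(1)(\beta-\frac12)+O(m^{-1/2})$ uniformly. By Rouch\'e's theorem there is a zero within $O(m^{-1/2})$ of $\beta=1/2$.

Section~\ref{sec:background} states a general theorem for separable Gaussian integrals and introduces the inversion map. Section~\ref{sec:opt} gives the algorithm. Section~\ref{sec:limited} contains the main argument, which replaces Gaussian noise by limited independence. Section~\ref{sec:illus} treats Ising models, Gaussian box probabilities and logistic regression. Proofs are collected in Appendix~\ref{app}.

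%--------------------------------------------------
\section{A formal background}\label{sec:background}
%--------------------------------------------------

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|X\|_q=(\E|X|^q)^{1/q}$ for a random vector $X$. The letter $G$ denotes a standard Gaussian vector, and $\Phi$ is the normal distribution function. Families of univariate functions act coordinatewise, so that $\psi(z)=(\psi_i(z_i))_{i\le n}$.

\subsection{Randomization and a separable integrand}

If $J=AA^T$, then $e^{\sigma^TJ\sigma/2}=\E e^{\sigma^TAG}$, and the spins can be summed one at a time given $G$. This Hubbard--Stratonovich identity also underlies \cite{BB}. It leads to an integral
\begin{equation}\label{eq:Z}
Z=\E\exp\Big(\sum_{i=1}^n\Lambda_i\big((AG)_i\big)\Big)=(2\pi)^{-n/2}\int_{\R^n}e^{-V(x)}dx,
\end{equation}
where $V(x)=|x|^2/2-\sum_i\Lambda_i((Ax)_i)$. We take $A$ to be $n\times n$; a rectangular matrix can be padded with zeros. We assume, for some $\delta\in(0,1]$ and $B\ge1$, that
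\begin{equation}\label{eq:ass}
\|A\|^2\le1-\delta,\qquad \sup_{z\in\R}|\Lambda_i^{(p+1)}(z)|\le p!\,B^{p-1}\quad\text{for all $i$ and all }p\ge1 .
\end{equation}
In particular $|\Lambda_i''|\le1$, so $\delta I\preceq\nabla^2V\preceq2I$.

In the next theorem an operation is an arithmetic operation, a comparison, or an evaluation of an elementary function, $\Phi^{-1}$, $\Lambda_i$ or $\Lambda_i'$. Bit complexity is addressed in the proof of Theorem~\ref{thm:ising}.

\begin{theorem}\label{thm:general}
Assume \eqref{eq:ass}, let $\gamma\in(0,1]$, and put $\ell=\log(2B/(\gamma\delta))$. The deterministic algorithm of Section~\ref{sec:opt} computes $\log Z$ within $\gamma n$, using at most
\[
\exp\big\{CB^2\delta^{-3}\ell^2(\ell+\log n)\big\}\cdot\log\big(3+|\nabla V(0)|\big)
\]
operations.
\end{theorem}

For log-Laplace transforms, the condition on higher derivatives is automatic.

\begin{lemma}\label{lem:tilt}
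Suppose $\Lambda(z)=\log\int e^{zw}\nu(dw)$ is finite and satisfies $\Lambda''\le1$ on $\R$. Then $\Lambda$ satisfies the bounds in \eqref{eq:ass} with $B=8$.
\end{lemma}

\subsection{A randomized descent and its inversion map}\label{sec:walk}

Let $\|A\|^2\le1-\delta$, and let the functions $\psi_i$ satisfy
\begin{equation}\label{eq:psi}
\sup_{z\in\R}|\psi_i^{(p)}(z)|\le p!\,B^{p-1}\quad\text{for all }p\ge1 .
\end{equation}
For a step size $\tau\in(0,1]$, the map $\Gamma(x)=(1-\tau)x+\tau A^T\psi(Ax)$ is $(1-\tau\delta)$-Lipschitz. A randomization $\omega=(\omega_0,\dots,\omega_{T-1})\in\R^N$, where $N=nT$, determines a path
\begin{equation}\label{eq:walk}
x_0=0,\qquad x_{t+1}=\Gamma(x_t)+\sqrt{2\tau}\,\omega_t .
\end{equation}
The forward map $\omega\mapsto x_T(\omega)$ composes $T$ nonlinear layers. The inversion map
\[
\omega_t=\big(x_{t+1}-(1-\tau)x_t-\tau A^T\psi(Ax_t)\big)/\sqrt{2\tau}
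\]
has only one, and that layer is separable.

The inversion map can test a candidate path $p_0,\dots,p_T$. Define the residuals
\begin{equation}\label{eq:res}
R_t=p_{t+1}-\Gamma(p_t)-\sqrt{2\tau}\,\omega_t .
\end{equation}
Then $|p_{t+1}-x_{t+1}|\le(1-\tau\delta)|p_t-x_t|+|R_t|$. Therefore, under any joint law of $\omega$ and the candidate,
\begin{equation}\label{eq:stab}
\|p_T-x_T\|_2\le(1-\tau\delta)^T\|p_0\|_2+\frac1{\tau\delta}\max_{t<T}\|R_t\|_2 .
\end{equation}

%--------------------------------------------------
\section{An approximating optimization and its correction}\label{sec:opt}
%--------------------------------------------------

\subsection{Approximate normalizer based on the optimizer}

We first minimize $V$ by iterating $x\mapsto A^T\Lambda'(Ax)$ from $0$. This map is $(1-\delta)$-Lipschitz, and $\nabla V(x)=x-A^T\Lambda'(Ax)$. Hence after $j$ steps the gradient has norm at most $(1-\delta)^j|\nabla V(0)|$. Stop at a point $x^*$ with $|\nabla V(x^*)|\le\gamma\delta/8$. Put $z^*=Ax^*$ and
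\[
\psi_i(z)=\Lambda_i'(z_i^*+z)-\Lambda_i'(z_i^*),\qquad F(y)=\sum_{i=1}^n\int_0^{(Ay)_i}\psi_i(z)\,dz .
\]
These functions $\psi_i$ satisfy \eqref{eq:psi} and vanish at $0$.

\begin{lemma}\label{lem:center}
We have $\big|\log Z+V(x^*)-\log\E e^{F(G)}\big|\le\gamma n/4$.
\end{lemma}

The value $-V(x^*)$ plays the role of the approximate log-normalizer in \cite{PT}. The correction $\log\E e^{F(G)}$ can be of order $n$, as it is for quadratic $\Lambda_i$, so it must be computed as well.

\subsection{Reduction to second moments}

We use thermodynamic integration; see \cite{GM}. For $\beta\ge1$, let $\mu_\beta$ have density proportional to $\exp(-|x|^2/2+F(x/\sqrt\beta))$, and put
\[
r(\beta)=\Big(\frac1n\int|x|^2\,\mu_\beta(dx)\Big)^{1/2}.
\]

\begin{lemma}\label{lem:integrate}
For every $\beta\ge1$ we have $r(\beta)^2\le1/\delta$. Set
\[
b=\lceil4/\gamma\rceil,\qquad K=\lceil2/(\gamma\delta)\rceil,\qquad \xi=\gamma\delta/(6b),
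\]
and let $\beta_j=1+j/K$ for $0\le j<(b-1)K$. If $|\hat r_j-r(\beta_j)|\le\xi$ for all $j$, then
\begin{equation}\label{eq:output}
\widehat F=-V(x^*)-\frac n2\log b+\frac n{2K}\sum_j\frac{\hat r_j^2}{\beta_j}
\end{equation}
is within $\gamma n$ of $\log Z$.
\end{lemma}

\subsection{Sampler: Langevin walk with enumerated noise}\label{sec:sampler}

Fix $\beta$, and run \eqref{eq:walk} with $A/\sqrt\beta$ in place of $A$. For Gaussian $\omega$ this is the unadjusted Langevin algorithm for $\mu_\beta$. The following estimate is of a standard type \citep{Dalalyan}.

\begin{lemma}\label{lem:ula}
We have $\big|n^{-1/2}\|x_T(G)\|_2-r(\beta)\big|\le(1-\tau\delta)^T\delta^{-1/2}+6\sqrt\tau/\delta$.
\end{lemma}

We replace $G$ by a normalized sum of vectors with limited independence, a generator used by \cite{Kane} for polynomial threshold functions. Set
\begin{equation}\label{eq:par}
\tau=\Big(\frac{\xi\delta}{24}\Big)^2,\qquad T=\Big\lceil\frac1{\tau\delta}\log\frac4{\xi\delta}\Big\rceil,\qquad\rho=\frac{\delta^{3/2}}{9B}.
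\end{equation}
Let $k\ge2$ be the least integer for which $L=\lceil1024k/\rho^2\rceil$ satisfies $5L2^{-k}\le\xi\tau\delta/4$. Let $Q$ be the least prime with $Q\ge\max(N,3)$ and $50LT\log Q\le\xi^2\delta Q/16$.

A \textit{seed} is a list of $L$ polynomials $U^1,\dots,U^L$ of degree less than $4k$ over the field $\mathbb F_Q=\{0,\dots,Q-1\}$. It defines $\widehat\omega\in\R^N$, whose coordinate $a\in\{0,\dots,N-1\}$ is
\[
\frac1{\sqrt L}\sum_{l=1}^L\Phi^{-1}\Big(\frac{U^l(a)+1/2}{Q}\Big).
\]
For each $\beta_j$, the algorithm runs the walk on all $Q^{4kL}$ seeds. It lets $\hat r_j$ be the square root of the average of $|x_T(\widehat\omega)|^2/n$, and it returns \eqref{eq:output}.

%--------------------------------------------------
\section{Approximation under limited independence}\label{sec:limited}
%--------------------------------------------------

We work with the walk of Section~\ref{sec:walk} and with $\rho$ as in \eqref{eq:par}. For a smooth map $x:\R^N\to\R^n$, let $D^jx$ be the $n\times N^j$ matrix whose $i$th row is the tensor $\nabla^jx_i/j!$. The first result bounds these matrices independently of $n$, $T$ and $\tau$.

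\begin{theorem}\label{thm:deriv}
For all $t$, $\omega$ and $j\ge1$,
\[
\|D^1x_t(\omega)\|\le\sqrt{2/\delta},\qquad\|D^jx_t(\omega)\|\le\rho^{-j}/B .
\]
Consequently, if $|v|\le1$, the Hilbert--Schmidt norm of $\nabla^j\langle v,x_t\rangle$ is at most $j!\rho^{-j}/B$.
\end{theorem}

It follows that the path is close to a low-degree polynomial in a small Gaussian perturbation of $\omega$. This is only an $L^2$ approximation under the Gaussian law. It does not by itself control a law with the same low moments, which may be singular with respect to the Gaussian.

To transfer the approximation, we insert the polynomial path into the inversion map. The only non-polynomial terms in the residual \eqref{eq:res} are univariate, and the next lemma approximates them everywhere.

\begin{lemma}\label{lem:poly}
Let $\psi:\R\to\R$ satisfy \eqref{eq:psi}, let $m\in\R$, and let $f_1,\dots,f_{k-1}$ be polynomials on $\R^N$ with $\deg f_j\le j$. Put $S=\max_j(B|f_j|)^{1/j}$. There is a polynomial $\pi$ of degree less than $k$ such that
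\[
\big|\psi(m+f_1+\dots+f_{k-1})-\pi\big|\le(4S)^k\quad\text{on all of }\R^N .
\]
\end{lemma}

Low moments thus certify that the residual is small, and \eqref{eq:stab} converts this into a statement about the true path.

\begin{theorem}\label{thm:step}
Let $k\ge2$ and $0<\eta\le\rho/(32\sqrt k)$. Let $Y\in\R^N$ have the same moments as $G$ up to total degree $4k$. Then for every $u\in\R^N$,
\[
\Big|\,\|x_T(u+\eta Y)\|_2-\|x_T(u+\eta G)\|_2\Big|\le\frac{5\sqrt n\,2^{-k}}{\tau\delta}.
\]
\end{theorem}

Since the bound is uniform in $u$, the $L$ summands of the noise can be replaced one at a time. This replacement scheme is the one used in \cite{Kane,OST,KM}. There the function being fooled is the sign of a given low-degree polynomial. Here the polynomial has to be constructed and certified.

\begin{remark}
\emph{Choice of expansion:} The proof uses a Hermite expansion of the path. A Taylor expansion at $u$ would require bounds on traces of derivatives, and Theorem~\ref{thm:deriv} gives these only with a loss in the dimension. The Hermite coefficients are used in the analysis alone; the algorithm never computes them.
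\end{remark}

%--------------------------------------------------
\section{Illustrations of the deterministic approach}\label{sec:illus}
%--------------------------------------------------

\subsection{Ising models}

Subtracting $cI$ from $J$ multiplies $Z(J,h)$ by $e^{-cn/2}$, so we may arrange that $J=AA^T$. Then \eqref{eq:Z} holds with $\Lambda_i(z)=\log(2\cosh(h_i+z))$. Lemma~\ref{lem:tilt} applies for every field, and this leads to Theorem~\ref{thm:ising}.

Because the fields are arbitrary, a few large positive eigenvalues can be handled by a grid, as in the randomized algorithm of \cite{KLR}.

\begin{corollary}\label{cor:rank}
Suppose $J=J_0+WW^T$ is given, where $w(J_0)\le1-\delta$ and $W\in\mathbb Q^{n\times d}$ with $1\le d\le n$. For $\varepsilon\le1$, Theorem~\ref{thm:ising} holds for $J$, with the running time multiplied by $\{n(2+\|W\|)/\varepsilon\}^{Cd}$.
\end{corollary}

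\subsection{Gaussian boxes and selection probabilities}

Let $X$ be Gaussian with a covariance $\Sigma$ of condition number at most $\kappa$. Let $I_1,\dots,I_n$ be intervals of positive length, possibly unbounded. After translating and rescaling, $\E X=0$ and $I\preceq\Sigma\preceq\kappa I$. Choose $A$ with $AA^T=I-\Sigma^{-1}$, and put
\[
\Lambda_i(z)=\log\int_{I_i}e^{zw-w^2/2}\frac{dw}{\sqrt{2\pi}} .
\]
Then $\mathbb P(X\in\prod_iI_i)=(\det\Sigma)^{-1/2}Z$, with $Z$ as in \eqref{eq:Z}. The function $\Lambda_i(z)-z^2/2$ is the logarithm of a convolution of log-concave functions, so $\Lambda_i''\le1$. By Lemma~\ref{lem:tilt}, \eqref{eq:ass} holds with $B=8$ and $\delta=1/\kappa$. Theorem~\ref{thm:general} with $\gamma=\varepsilon/n$ gives the following.

\begin{corollary}\label{cor:box}
For $\varepsilon\le1$, the probability $\mathbb P(X\in\prod_iI_i)$ can be computed deterministically within a factor $e^{\pm\varepsilon}$, using
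\[
\exp\{C\kappa^3\log^3(2n\kappa/\varepsilon)\}\cdot\log(3+|\Lambda'(0)|)
\]
operations.
\end{corollary}

Generators for Gaussian polytopes \citep{CDS} give additive error, which is uninformative for probabilities of size $e^{-\Theta(n)}$. \cite{Barvinok26} obtains relative error in quasi-polynomial time for certain Gaussian integrals whose factors each involve few coordinates. Corollary~\ref{cor:box} requires neither sparsity nor weak dependence.

The corollary covers the normalizer in \cite{PT}. For Gaussian data and randomization with covariances $\Sigma_f$ and $\Sigma_g$, their inversion map $\omega=Ds+Po+q$ makes the optimization variables Gaussian with covariance $P^{-1}(\Sigma_g+D\Sigma_fD^T)P^{-T}$. For the Lasso, the selection region is a box in these variables. So whenever this covariance has polylogarithmic condition number, the selection probability can be approximated to relative error in deterministic quasi-polynomial time.

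\subsection{Logistic regression}

Consider covariates $v_i$, responses $y_i\in\{-1,1\}$ and a standard Gaussian prior. Let $W$ have rows $y_iv_i^T/2$. The marginal likelihood equals $\det(I+W^TW)^{-1/2}Z$, where
\[
A=W(I+W^TW)^{-1/2},\qquad\Lambda_i(z)=z^2/2+z-\log(2\cosh z).
\]
Here $\Lambda_i''=\tanh^2$, and the higher derivatives are those of $-\log\cosh$. Hence Theorem~\ref{thm:general} applies with $B=8$ and $\delta=1/(1+\|W\|^2)$.

%--------------------------------------------------
\section{Concluding remarks}
%--------------------------------------------------

Deterministic quasi-polynomial algorithms reach the same spectral threshold for Ising partition functions as Markov chains do. The proof uses contraction of the walk and the explicit separable form of its inverse. Some explicit structure is to be expected in a result of this kind, since convexity and oracle access alone do not permit efficient deterministic volume approximation \citep{BF}.

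The constants are large, and the algorithm is not intended for practical use. Two questions remain. The first is whether relative error can be attained in polynomial time. The second is whether the exponential dependence on a power of $1/\delta$ can be removed, which would extend Corollary~\ref{cor:box} to poorly conditioned covariances.

\appendix
%--------------------------------------------------
\section{Proofs of Theorems}\label{app}
%--------------------------------------------------

We use two standard facts about the expansion $f=\sum_{l\ge0}f_l$ of a function in Gaussian $L^2$ into Hermite components of degree $l$; see \cite{Janson}. If $f$ is smooth with bounded derivatives of every positive order, then
\begin{equation}\label{eq:sob}
\E\|\nabla^jf(G)\|_{\HS}^2=\sum_{l\ge j}\frac{l!}{(l-j)!}\|f_l(G)\|_2^2\ \ge\ j!\sum_{l\ge j}\|f_l(G)\|_2^2 .
\end{equation}
For $q\ge2$, hypercontractivity gives
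\begin{equation}\label{eq:hyper}
\|f_j(G)\|_q\le(q-1)^{j/2}\|f_j(G)\|_2 .
\end{equation}

\subsection{Results in Section \ref{sec:limited}}

\noindent\textbf{Proof of Theorem \ref{thm:deriv}:}
\begin{proof}
Let $M_t$ be the Jacobian of $\Gamma$ at $x_t$, so that $\|M_t\|\le1-\tau\delta$. Put $a_j=\sup_{t,\omega}\|D^jx_t(\omega)\|$. Since $x_t$ does not depend on $\omega_t$,
\[
(D^1x_{t+1})(D^1x_{t+1})^T=M_t(D^1x_t)(D^1x_t)^TM_t^T+2\tau I .
\]
Thus $\|D^1x_{t+1}\|^2\le(1-\tau\delta)\|D^1x_t\|^2+2\tau$, which gives $a_1\le\sqrt{2/\delta}$.

For matrices $E,E'$ with $n$ rows, let $E\odot E'$ be the matrix whose $i$th row is the tensor product of their $i$th rows. It is a row submatrix of $E\otimes E'$, so
\begin{equation}\label{eq:schur}
\|E\odot E'\|\le\|E\|\,\|E'\| .
\end{equation}
Let $\Pi_j$ be the orthogonal projection of $(\R^N)^{\otimes j}$ onto symmetric tensors. With $z=Ax_t$, the chain rule reads
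\[
D^j[\psi(z)]=\sum_{p=1}^j\diag\Big(\frac{\psi_i^{(p)}(z_i)}{p!}\Big)\sum_{\substack{j_1+\dots+j_p=j\\ j_1,\dots,j_p\ge1}}\big(D^{j_1}z\odot\dots\odot D^{j_p}z\big)\Pi_j .
\]
Indeed, the rows on both sides are symmetric tensors, and they agree on every $e^{\otimes j}$ by composition of Taylor expansions along the direction $e$.

For $j\ge2$, differentiate \eqref{eq:walk}. The term $p=1$ combines with $(1-\tau)D^jx_t$ to give $M_tD^jx_t$. By \eqref{eq:psi}, \eqref{eq:schur} and $\|A\|\le1$,
\[
\|D^jx_{t+1}\|\le(1-\tau\delta)\|D^jx_t\|+\tau\sum_{p=2}^jB^{p-1}\sum_{j_1+\dots+j_p=j}a_{j_1}\cdots a_{j_p}.
\]
Since $D^jx_0=0$, we obtain
\[
a_j\le\frac1\delta\sum_{p=2}^jB^{p-1}\sum_{j_1+\dots+j_p=j}a_{j_1}\cdots a_{j_p}.
\]

Put $s_j=\sum_{l\le j}a_l\rho^l$. We have $s_1\le\sqrt2\,\delta/(9B)\le\delta/(6B)$. If $s_{j-1}\le\delta/(4B)$, then
\[
s_j\le s_1+\frac{Bs_{j-1}^2}{\delta(1-Bs_{j-1})}\le\frac\delta{6B}+\frac\delta{12B}=\frac\delta{4B}.
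\]
By induction, $a_j\rho^j\le1/B$ for all $j$. Finally, $\nabla^j\langle v,x_t\rangle=j!\,(D^jx_t)^Tv$.
\end{proof}

\noindent\textbf{Proof of Lemma \ref{lem:poly}:}
\begin{proof}
For $l\ge1$, define
\[
\pi_l=\sum_{p=1}^l\frac{\psi^{(p)}(m)}{p!}\sum_{\substack{j_1+\dots+j_p=l\\1\le j_1,\dots,j_p<k}}f_{j_1}\cdots f_{j_p},\qquad \pi=\psi(m)+\sum_{l=1}^{k-1}\pi_l .
\]
Then $\deg\pi_l\le l$. Each term of $\pi_l$ is at most $B^{p-1}B^{-p}S^l\le S^l$ in absolute value. There are at most $2^{l-1}$ terms, so $|\pi_l|\le(2S)^l/2$.

Suppose that $S\le1/4$ at the point considered. Then $\sum_j|f_j|\le1/(3B)$. By \eqref{eq:psi} and Taylor's theorem, the Taylor series of $\psi$ at $m$ converges to $\psi(m+\sum_jf_j)$. It remains absolutely convergent after the products are expanded. The error is therefore at most $\sum_{l\ge k}|\pi_l|\le(2S)^k$.

Suppose instead that $S>1/4$. Since $\psi$ is $1$-Lipschitz, the error is at most
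\[
\sum_{l=1}^{k-1}\big(|f_l|+|\pi_l|\big)\le\sum_{l=1}^{k-1}(2S)^l=\sum_{l=1}^{k-1}2^{-l}(4S)^l\le(4S)^k .\qedhere
\]
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:step}:}
\begin{proof}
Put $\theta=\eta/\rho\le1/(32\sqrt k)$ and $X_t(y)=x_t(u+\eta y)$. Let $p_t$ be the coordinatewise Hermite projection of $X_t$ onto degrees less than $k$. In particular $p_0=0$.

\textit{Step 1: approximation under the Gaussian law.}
Let $|v|\le1$ and $f=\langle v,X_t\rangle$. Theorem~\ref{thm:deriv} gives $\|\nabla^jf\|_{\HS}\le j!\,\theta^j/B$. By \eqref{eq:sob}, for every $j\ge1$,
\begin{equation}\label{eq:tail}
\Big(\sum_{l\ge j}\|f_l(G)\|_2^2\Big)^{1/2}\le\frac{\sqrt{j!}\,\theta^j}{B}\le\frac{(\theta\sqrt j)^j}{B}.
\end{equation}
Take $j=k$ and let $v$ range over the coordinate vectors. This gives
\begin{equation}\label{eq:gauss}
\|p_t(G)-X_t(G)\|_2\le\sqrt n\,2^{-k}.
\end{equation}
Let $R_t(y)$ be the residual \eqref{eq:res} of the path $(p_t(y))_t$ at $\omega=u+\eta y$. Then
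\[
R_t=(p_{t+1}-X_{t+1})-(\Gamma(p_t)-\Gamma(X_t)),
\]
so $\|R_t(G)\|_2\le2\sqrt n\,2^{-k}$.

\textit{Step 2: the residual is nearly a polynomial under both laws.}
Fix $t$ and $i$, and let $v$ be the $i$th row of $A$. Then $|v|\le1$ and $(Ap_t)_i=f_0+f_1+\dots+f_{k-1}$, where $f_0$ is constant.

For $1\le j<k$, put $q_j=2\lceil k/j\rceil$. This is an even integer with $2k\le jq_j\le4k$. Hence $f_j^{q_j}$ has the same expectation under $Y$ and $G$. By \eqref{eq:hyper} and \eqref{eq:tail}, under either law,
\[
\|Bf_j\|_{q_j}\le\big(\theta\sqrt{jq_j}\big)^j\le16^{-j}.
\]
Since $2k/j\le q_j$, the function $S$ of Lemma~\ref{lem:poly} satisfies
\[
\E S^{2k}\le\sum_{j=1}^{k-1}\E|Bf_j|^{2k/j}\le k\,16^{-2k}.
\]
That lemma provides a polynomial $\pi_{t,i}$ of degree less than $k$ such that, under both laws,
\[
\big\|\psi_i((Ap_t)_i)-\pi_{t,i}\big\|_2\le\sqrt k\,4^{-k}\le2^{-k}.
\]
Replace each $\psi_i((Ap_t)_i)$ in $R_t$ by $\pi_{t,i}$, and call the result $\widetilde R_t$. It is a vector of polynomials of degree less than $k$. Since $\tau\|A\|\le1$, we have $\|R_t-\widetilde R_t\|_2\le\sqrt n\,2^{-k}$ under both laws.

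\textit{Step 3: transfer.}
The polynomial $|\widetilde R_t|^2$ has degree less than $2k$, so $\|\widetilde R_t(Y)\|_2=\|\widetilde R_t(G)\|_2$. Therefore
\[
\|R_t(Y)\|_2\le\|R_t(G)\|_2+2\sqrt n\,2^{-k}\le4\sqrt n\,2^{-k}.
\]
By \eqref{eq:stab},
\[
\|p_T(Y)-X_T(Y)\|_2\le\frac{4\sqrt n\,2^{-k}}{\tau\delta}.
\]
Also $\|p_T(Y)\|_2=\|p_T(G)\|_2$. Together with \eqref{eq:gauss} and $\tau\delta\le1$, this proves the theorem.
\end{proof}

\subsection{Results in Section \ref{sec:opt}}

Since $\psi(0)=0$ and $|\psi_i'|\le1$,
\begin{equation}\label{eq:F}
|\nabla F(y)|\le(1-\delta)|y|,\qquad|F(y)|\le(1-\delta)|y|^2/2 .
\end{equation}
Let $X$ have density proportional to $\exp(-\langle v,y\rangle-|y|^2/2+F(y))$. Integration by parts and \eqref{eq:F} give
\[
n=\E\langle v+X-\nabla F(X),X\rangle\ge\delta\|X\|_2^2-|v|\,\|X\|_2 .
\]
Solving the quadratic inequality,
\begin{equation}\label{eq:mom}
\|X\|_2\le\sqrt{n/\delta}+|v|/\delta .
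\end{equation}

\noindent\textbf{Proof of Lemma \ref{lem:center}:}
\begin{proof}
With $v=\nabla V(x^*)$, we have
\[
V(x^*+y)=V(x^*)+\langle v,y\rangle+|y|^2/2-F(y).
\]
The quantity to be bounded is thus the increment of $s\mapsto\log\E e^{F(G)-s\langle v,G\rangle}$ over $[0,1]$. By \eqref{eq:mom}, the derivative of this function has absolute value at most $|v|\cdot2\sqrt n/\delta\le\gamma n/4$.
\end{proof}

\noindent\textbf{Proof of Lemma \ref{lem:integrate}:}
\begin{proof}
The function $F(\cdot/\sqrt\beta)$ also satisfies \eqref{eq:F}. So \eqref{eq:mom} with $v=0$ gives $r(\beta)^2\le1/\delta$.

Put $M(\beta)=nr(\beta)^2/\beta$. The convex function $\beta\mapsto\log\int e^{-\beta|y|^2/2+F(y)}dy$ has derivative $-M(\beta)/2$. Hence $M$ is nonincreasing, and
\[
\log\E e^{F(G)}=\log\E e^{F(G/\sqrt b)}-\frac n2\log b+\frac12\int_1^bM(\beta)\,d\beta .
\]

There are three errors. First, by \eqref{eq:F}, the expectation on the right lies between $(1+1/b)^{-n/2}$ and $(1-1/b)^{-n/2}$. Its logarithm therefore has absolute value at most $n/b\le\gamma n/4$. Second, replacing the last term by its left Riemann sum costs at most $M(1)/(2K)\le\gamma n/4$. Third, $|\hat r_j^2-r(\beta_j)^2|\le3\xi/\delta$, so using $\hat r_j$ costs at most $3nb\xi/(2\delta)=\gamma n/4$. Lemma~\ref{lem:center} accounts for the remaining $\gamma n/4$.
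\end{proof}

\noindent\textbf{Proof of Lemma \ref{lem:ula}:}
\begin{proof}
Let $U(x)=|x|^2/2-F(x/\sqrt\beta)$, so that $\Gamma(x)=x-\tau\nabla U(x)$. Let $X(s)$ be the stationary solution of $dX=-\nabla U(X)\,ds+\sqrt2\,dW$, whose marginal law is $\mu_\beta$. Define $\omega_t=(W((t+1)\tau)-W(t\tau))/\sqrt\tau$; then $\omega$ is standard Gaussian.

Integration by parts gives $\E|\nabla U(X)|^2=\E\Delta U(X)\le2n$. Thus, for $s\le\tau$,
\[
\|X(s)-X(0)\|_2\le s\sqrt{2n}+\sqrt{2ns}\le2\sqrt{2n\tau}.
\]
The candidate path $p_t=X(t\tau)$ has residuals
\[
R_t=-\int_0^\tau\big(\nabla U(X(t\tau+s))-\nabla U(X(t\tau))\big)\,ds .
\]
As $\nabla U$ is $2$-Lipschitz, $\|R_t\|_2\le6\tau\sqrt{n\tau}$. Now apply \eqref{eq:stab}, using $\|p_0\|_2=\|p_T\|_2=\sqrt n\,r(\beta)\le\sqrt{n/\delta}$.
\end{proof}

\subsection{The main theorems and the illustrations}

\noindent\textbf{Proof of Theorem \ref{thm:general}:}
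\begin{proof}
By Lemma~\ref{lem:integrate}, it suffices to prove $|\hat r_j-r(\beta_j)|\le\xi$. With the parameters \eqref{eq:par}, Lemma~\ref{lem:ula} gives
\begin{equation}\label{eq:e1}
\big|n^{-1/2}\|x_T(G)\|_2-r(\beta_j)\big|\le\xi/2 .
\end{equation}

\textit{Replacement.}
Choose the seed uniformly. For the analysis only, draw independent uniform variables $\zeta_a^l$ on $(0,1)$, and set
\[
Y_a^l=\Phi^{-1}\big((U^l(a)+\zeta^l_a)/Q\big).
\]
By polynomial interpolation, any $4k$ or fewer coordinates of $Y^l$ are independent standard Gaussians. So $Y^l$ has Gaussian moments up to degree $4k$. The vectors $Y^1,\dots,Y^L$ are independent.

Let $G^1,\dots,G^L$ be further independent standard Gaussian vectors. Put $\eta=L^{-1/2}\le\rho/(32\sqrt k)$ and
\[
H_l=\eta\,(Y^1+\dots+Y^l+G^{l+1}+\dots+G^L).
\]
To compare $H_{l-1}$ and $H_l$, condition on their $L-1$ common summands. By Theorem~\ref{thm:step}, the two conditional $L^2$ norms of $x_T$ differ by at most $5\sqrt n\,2^{-k}/(\tau\delta)$. The triangle inequality in $L^2$ gives the same bound for the unconditional norms. Since $H_0$ is standard Gaussian, summing over $l$ yields
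\begin{equation}\label{eq:e2}
n^{-1/2}\big|\,\|x_T(H_L)\|_2-\|x_T(G)\|_2\big|\le\frac{5L2^{-k}}{\tau\delta}\le\frac\xi4 .
\end{equation}

\textit{Rounding.}
Let $\widehat Y_a^l$ be obtained from $Y_a^l$ by replacing $\zeta_a^l$ with $1/2$. Both lie in the same one of $Q$ intervals, each of Gaussian probability $1/Q$. Put $c=\Phi^{-1}(1-1/Q)\le\sqrt{2\log Q}$.

The bounded intervals have total length $2c$, so they contribute at most $4c^2/Q$ to $\E(Y_a^l-\widehat Y_a^l)^2$. On each unbounded interval the two variables have the same sign, the conditional second moment of $Y_a^l$ is at most $c^2+2$, and $(\widehat Y_a^l)^2\le2\log(2Q)$. Altogether,
\[
\E(Y_a^l-\widehat Y_a^l)^2\le25(\log Q)/Q .
\]
By the Lipschitz bound in Theorem~\ref{thm:deriv},
\begin{equation}\label{eq:e3}
n^{-1/2}\|x_T(H_L)-x_T(\widehat\omega)\|_2\le\Big(\frac{50LT\log Q}{\delta Q}\Big)^{1/2}\le\frac\xi4 .
\end{equation}
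Since $\hat r_j=n^{-1/2}\|x_T(\widehat\omega)\|_2$, adding \eqref{eq:e1}--\eqref{eq:e3} proves the required accuracy.

\textit{Cost.}
The quantities $1/\xi$, $1/\tau$, $T$ and $bK$ are polynomial in $2/(\gamma\delta)$. It follows that
\[
k=O(\ell),\qquad L=O(B^2\delta^{-3}\ell),\qquad\log Q=O(\ell+\log n).
\]
The number of seeds is therefore $Q^{4kL}=\exp\{O(B^2\delta^{-3}\ell^2(\ell+\log n))\}$. Each run costs a polynomial in $n$, $T$, $L$ and $Q$. Finding $x^*$ takes $O(\delta^{-1}\log(2+|\nabla V(0)|/(\gamma\delta)))$ iterations of $O(n^2)$ operations each.
\end{proof}

\noindent\textbf{Proof of Lemma \ref{lem:tilt}:}
\begin{proof}
Fix $z$. Let $X$ be a variable with law proportional to $e^{zw}\nu(dw)$, minus its mean. Since $\Lambda''\le1$, we have $\E e^{sX}\le e^{s^2/2}$ for real $s$. For complex $|s|\le1/2$,
\[
|\E e^{sX}-1|\le\E\big(e^{|X|/2}-1-|X|/2\big)\le2\,\E\big(\cosh(X/2)-1\big)\le2(e^{1/8}-1)<0.27 .
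\]
So $\log\E e^{sX}$ is analytic on this disc and bounded there by $1/3$. For $p\ge2$, Cauchy's estimate gives
\[
|\Lambda^{(p+1)}(z)|\le(p+1)!\,2^{p+1}/3\le p!\,8^{p-1}.
\]
The case $p=1$ follows from the hypothesis and the convexity of $\Lambda$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:ising}:}
\begin{proof}
By bisection, find a rational $c$ with $\delta/4\le\lambda_{\min}(J)-c\le\delta/2$. The spectrum of $J'=J-cI$ lies in $[\delta/4,1-\delta/2]$. Truncate the binomial series for $(I-(I-J'))^{1/2}$ after $O(\delta^{-1}\ell)$ terms. This gives a rational symmetric $A$ with
\[
\|A^2-J'\|\le\min\{\delta/4,\ \varepsilon/n\}.
\]
Then $\|A\|^2\le1-\delta/4$ and
\[
\big|\log Z(J,h)-cn/2-\log Z(A^2,h)\big|\le\varepsilon/2 .
\]

The quantity $Z(A^2,h)$ equals \eqref{eq:Z} with $\Lambda_i(z)=\log(2\cosh(h_i+z))$. These are log-Laplace transforms with $\Lambda_i''\le1$, and $|\nabla V(0)|\le\sqrt n$. Apply Lemma~\ref{lem:tilt} and Theorem~\ref{thm:general} with $B=8$, with $\delta/4$ in place of $\delta$, and with $\gamma=\varepsilon/(4n)$.

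The remaining $\varepsilon/4$ covers finite precision. The centering iteration is a contraction, so rounded iterates reach a rational $x^*$ satisfying the stopping rule. In the walk, rounding errors are residuals in the sense of \eqref{eq:res}, and \eqref{eq:stab} amplifies them by at most $1/(\tau\delta)$ for the value of $\delta$ in use. The functions $\tanh$, $\log\cosh$ and the required normal quantiles can be evaluated to the needed absolute accuracy in polynomial time. Thus a word length polynomial in the input length, $\ell$ and $1/\delta$ suffices.
\end{proof}

\noindent\textbf{Proof of Corollary \ref{cor:rank}:}
\begin{proof}
We have $Z(J,h)=\int_{\R^d}f(y)\,dy$, where
\[
f(y)=(2\pi)^{-d/2}e^{-|y|^2/2}Z(J_0,h+Wy).
\]
The density $f/Z(J,h)$ is a mixture of unit-covariance Gaussians. Their centers $W^T\sigma$ have norm at most $R_0=\sqrt n\,\|W\|$. Take an integer $R\ge R_0+\sqrt{2\log(20d/\varepsilon)}$ of the same order as this bound. The cube $[-R,R]^d$ contains all but a fraction $\varepsilon/10$ of the mass.

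On this cube $|\nabla\log f|\le\sqrt d\,R+R_0$. So it can be divided into $\{n(2+\|W\|)/\varepsilon\}^{Cd}$ equal cubes, on each of which $\log f$ varies by at most $\varepsilon/10$. Evaluate $\log f$ at their centers within $\varepsilon/2$ by Theorem~\ref{thm:ising}, and form the Riemann sum. Its logarithm is within $\varepsilon$ of $\log Z(J,h)$.
\end{proof}

\end{document}
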